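\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\SM}{\mathsf{SM}}
\newcommand{\adv}{\mathsf{adv}}
\newcommand{\rec}{\mathsf{rec}}
\newcommand{\acc}{\mathsf{accept}}
\newcommand{\rej}{\mathsf{reject}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{One-Way Sensing Heads Cannot Do String Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
String matching is the problem of deciding whether a pattern occurs in a text. Galil and Seiferas conjectured that it cannot be solved by a deterministic finite automaton with any number of one-way heads. Jiang and Li proved this for heads that cannot detect each other. For sensing heads, which can, it was known only for up to three heads.

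We prove the conjecture for any number of sensing heads. In fact, such an automaton cannot tell a random text from one in which a random pattern has been planted, even if it is probabilistic and has $n^{\delta}$ states, where $\delta>0$ is a small constant. It follows that bounded-error string matching with a fixed number of one-way heads needs $\Omega(\log n)$ space, which is tight from three heads on. With counters in place of a work tape, it needs time $n^{1+\Omega(1)}$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Finding a word inside a longer word is one of the basic operations on textual data. This task, known as \emph{string matching}, can be solved in linear time (see \cite{KMP77}), and it needs very little machinery: Galil and Seiferas \cite{GS83} showed that linear time is enough for a finite automaton with six two-way heads. Here we consider whether the heads have to move backwards at all.

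We treat string matching as the language
\[
\SM := \{\, x\#y \mid x,y\in\{0,1\}^* \text{ and $x$ is a factor of $y$} \,\},
\]
where $x$ is the \emph{pattern} and $y$ is the \emph{text}. We begin with the automata in question and the known lower bounds for them, and then explain why sensing heads call for a different argument.

\subsection*{Multi-Head Automata}
A multi-head finite automaton has several read-only heads on a single tape (see \cite{HKM09} for a survey). With two-way heads, these automata characterize logarithmic space \cite{Har72}. With one-way heads, they are weak enough to allow lower bounds for natural languages, such as those behind the theorem of Yao and Rivest \cite{YR78} that $k+1$ heads are better than $k$.

The heads are \emph{sensing} if the finite control is told which of them are on the same cell. This adds expressive power. Three sensing one-way heads recognize $\{\mathsf{a}^{n^2}\mid n\ge 1\}$, whereas non-sensing one-way heads recognize only regular languages over a unary alphabet (see \cite{HKM09}).

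\subsection*{The Conjecture of Galil and Seiferas}
The conjecture, which goes back to \cite{GS83}, is that no deterministic one-way multi-head finite automaton recognizes $\SM$. Li and Yesha \cite{LY86} proved it for two heads (see also \cite{CR87}), and Ger\'eb-Graus and Li \cite{GL94} proved it for three heads, which may be sensing. Jiang and Li \cite{JL96} then proved it for any number of non-sensing heads. To the best of our knowledge, the last two results are still the strongest known (see \cite{Pet14} for a summary), which leaves open the case of four or more sensing heads.

\subsection*{Sensing Heads as Counters}
The distance between two sensing heads is a counter with a zero test. A sensing automaton can thus run an arbitrary counter program, as long as there is text left for its heads to move over. On inputs of length $n$, these counters hold $\Theta(\log n)$ bits, which is the size of a fingerprint of the pattern. Hence it is not enough to count the bits in a configuration. We use instead that this memory is slow: a counter with value $v$ has no effect on the next $v$ steps. This observation is classical for counter machines (see \cite{FMR68}). The difficulty here is that the heads also read. They visit each part of the text $k$ times, and they can wait at places that resemble the pattern.

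\subsection*{Other Related Models}
A nondeterministic automaton recognizes $\SM$ with two one-way heads. The randomized algorithm of Karp and Rabin \cite{KR87} needs three one-way heads and $O(\log n)$ bits of work space. Finally, $\SM$ is defined by a regular expression with a single back-reference. Petersen \cite{Pet14} showed that all expressions with back-references can be simulated by nondeterministic automata with sensing one-way heads, asked whether a simpler model suffices, and obtained a partial answer from \cite{GL94,JL96}.

\subsection*{Contributions of this Paper}
We prove that for every $k$, no finite automaton with $k$ sensing one-way heads recognizes $\SM$ (Theorem~\ref{thm:main}). This holds for deterministic automata and also for probabilistic automata with bounded error, and it holds for patterns of logarithmic length. We also show that bounded-error string matching with $k$ one-way heads requires $\Omega(\log n)$ work space, which matches the Karp--Rabin bound, and that it requires time $n^{1+\Omega(1)}$ if the machine has counters instead of a work tape (Corollary~\ref{cor:resources}).

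All of these follow from one average-case result (Theorem~\ref{thm:planted}): the automaton accepts a uniformly random text with almost the same probability as a text in which the pattern has been planted. To show this, we cut the text into blocks and look for blocks that the automaton treats exactly as it would treat the pattern. We run $k$ copies of the automaton side by side, so that all $k$ visits to a block happen at once. We then choose a scale at which, most of the time, any two heads are either close or very far apart, and each head has either just moved or been idle for very long. At such times, the near future depends only on a small amount of data and on text that has not been read recently. We show that neither of these can be adapted to the pattern often enough.

The proof does not use the earlier lower bounds for $\SM$. Its standard ingredients are a cut-and-paste argument in the style of \cite{YR78}, a pigeonhole argument over scales, the first-moment bound for monotone chains known from longest increasing subsequences (see \cite{Ham72}), and Azuma's inequality.

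\subsection*{Structure of this Paper}
We define the automata and the input distributions in Section~\ref{sec:preliminaries}. Section~\ref{sec:planted} proves the average-case result for deterministic automata. In Section~\ref{sec:applying} we add coins and counters and derive the lower bounds for $\SM$. Section~\ref{sec:conclusions} lists some remaining questions.

\section{Preliminaries}
\label{sec:preliminaries}

Let $[k]:=\{1,\ldots,k\}$. A word $x$ is a \emph{factor} of $y$ if $y=y'xy''$ for some words $y',y''$. For $A\subseteq\{0,1\}^\ell$, let $\mu(A):=|A|/2^\ell$. We write $\ind_{\mathcal{A}}$ for the indicator of an event $\mathcal{A}$, and logarithms are to base~$2$. We use \emph{Azuma's inequality} \cite{Azu67}: if $Y_1,\ldots,Y_s$ is a martingale difference sequence with $|Y_\ell|\le B$ for all $\ell$, then $\Pr[\sum_\ell Y_\ell\le -z]\le\exp(-z^2/(2sB^2))$ for all $z>0$.

\subsection*{Multi-Head Automata}
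For an input $u\in\{0,1,\#,\$\}^N$, the tape consists of the cells $0,\ldots,N$ and holds $u$ followed by the endmarker~$\dashv$. An \emph{observation} of $k$ heads consists of the $k$ scanned symbols and the set of pairs of heads that are on the same cell.

\begin{defi}
A \emph{$k$-head automaton} is a triple $M=(Q,q_0,\Delta)$, where:
\begin{itemize}
\item $Q$ is a finite set of states, and $q_0\in Q$ is the initial state;
\item $\Delta$ maps each state and observation to a probability distribution over \emph{results}. A result is one of the \emph{answers} $\acc$ and $\rej$, or a pair $(q,H)$, where $q\in Q$ and $H\subseteq[k]$ contains no head that scans $\dashv$.
\end{itemize}
We call $M$ \emph{deterministic} if each of these distributions is concentrated on one result.
\end{defi}

A \emph{configuration} consists of a state and $k$ head positions. The automaton starts in $q_0$ with all heads on cell~$0$. In each step it draws a result. On an answer it halts, and on $(q,H)$ it enters $q$ and moves the heads in $H$ one cell to the right. Thus all our automata are one-way and sensing. We say that $M$ \emph{recognizes a language with bounded error} if it accepts its members with probability at least $2/3$, and all other words with probability at most $1/3$. This includes recognition by a deterministic automaton.

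We call $M$ \emph{normal} if, in every configuration, the next step halts if all heads scan $\dashv$, and moves exactly one head otherwise. A normal automaton halts after exactly $kN+1$ steps.

\begin{lem}
\label{lem:normal}
For every $k$-head automaton $M$ with state set $Q$, there is a normal $k$-head automaton with at most $2^k(|Q|+2)$ states that accepts every input with the same probability. It is deterministic if $M$ is.
\end{lem}
\begin{proof}
The new states are the pairs $(q,H)$ with $q\in Q\cup\{\acc,\rej\}$, where $H\subseteq[k]$ holds the heads that still have to be moved. While $M$ moves no head, its observation does not change. So every state $q$ and observation determine the distribution of the first result that is not of the form $(q',\emptyset)$, where we count the event that there is no such result as $\rej$. In state $(q,\emptyset)$ with $q\in Q$, the new automaton draws this result. If it is $(q',H)$, it moves the heads in $H$ one at a time, starting in the same step. If it is an answer, it moves all heads to $\dashv$ one at a time, again starting in the same step, and then gives that answer. In the unreachable configurations where a head that has to be moved scans $\dashv$, it proceeds as for the answer $\rej$.
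\end{proof}

\subsection*{Random and Planted Inputs}
We compare two input distributions. Both end in a random suffix, which Section~\ref{sec:applying} uses to simulate coins and counters.

\begin{defi}
\label{def:inputs}
Let $t\ge1$, $m\ge 2$ and $r\ge0$. Choose $x,y_0,\ldots,y_{t-1}\in\{0,1\}^m$, $\rho\in\{0,1\}^r$ and $J\in\{0,\ldots,t-1\}$ uniformly and independently. The \emph{random input} is
\[
u := x\,\#\,y_0y_1\cdots y_{t-1}\,\$\,\rho .
\]
We call $y_i$ the content of \emph{block $i$}, and write $u[i\leftarrow y]$ for the word obtained by replacing this content with $y$. The \emph{planted input} is $u^*:=u[J\leftarrow x]$. The \emph{advantage} of $M$ is
\[
\adv_{t,m,r}(M):=\bigl|\Pr[M\text{ accepts }u]-\Pr[M\text{ accepts }u^*]\bigr|.
\]
We define $\adv_{t,m}(M)$ in the same way, with the suffix $\$\rho$ omitted from both inputs.
\end{defi}

\begin{exa}
\label{exa:advantage}
Let $m=\lceil 2\log t\rceil$ and omit the suffix. The planted input is always in $\SM$. The random input is in $\SM$ with probability at most $tm2^{-m}\le m/t$. So if $M$ recognizes $\SM$ with bounded error, then $\adv_{t,m}(M)\ge 1/3-m/t$.
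\end{exa}

\section{A Lower Bound for Planted Occurrences}
\label{sec:planted}

Our goal in this section is to show that a deterministic automaton has almost no advantage, even if its number of states grows polynomially with a small exponent.

\begin{thm}
\label{thm:planted}
For all $k\ge1$ and $\eps>0$ there is a $\delta\in(0,1]$ such that the following holds for all sufficiently large $t$. If $2\le m\le t^\delta$, $r\le t^{1+\delta}$, and $M$ is a deterministic $k$-head automaton with at most $t^\delta$ states, then $\adv_{t,m,r}(M)\le\eps$.
\end{thm}

We prove this by means of a weight $W\ge 0$ on random inputs and two lemmas about it. Lemma~\ref{lem:weights} shows that, after weighting by $W$, each answer is at most as likely on the random input as it is on the planted input. Lemma~\ref{lem:W} shows that $W$ is rarely much less than~$1$. Sections~\ref{subsec:frames} to~\ref{subsec:weights} lead to the definition of $W$ and the first lemma, and Sections~\ref{subsec:locality} and~\ref{subsec:concentration} prove the second.

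We fix $k$ and $\eps$, and let $K:=k^2$. Asymptotic notation refers to $t\to\infty$ and is uniform in $M$, $m$ and $r$. By Lemma~\ref{lem:normal}, we assume that $M$ is normal and has $O(t^\delta)$ states. Let $N:=|u|$ and $a_j:=m+1+jm$ for $0\le j\le t$, so that block $j$ occupies the cells $a_j,\ldots,a_{j+1}-1$. We call the cells of the blocks and of $\rho$ the \emph{random cells}. Their contents are uniform bits, independent of each other and of $x$.

\subsection{Frames}
\label{subsec:frames}

The heads may cross a block at very different times. We bring these visits together by following $k$ configurations at once.

\begin{defi}
A \emph{frame of index $j$} is a $k$-tuple of configurations such that, for every $h\in[k]$, head $h$ of the $h$-th configuration is on cell $a_j$. On a given tape, \emph{round $j$} (for $j<t$) transforms a frame of index $j$ into a frame of index $j+1$. For $h=1,\ldots,k$ in turn, it runs $M$ from the $h$-th configuration until head $h$ arrives on $a_{j+1}$. We call this computation the \emph{$h$-th passage} of the round. The \emph{cost} of the round is the total number of steps in its passages.
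\end{defi}

As $M$ is normal, rounds are defined for every frame, whether or not its configurations are reachable. A frame has $K$ head positions, which we call \emph{pointers}. The pointer $(h,h')$ is head $h'$ of the $h$-th configuration, and the pointers $(h,h)$ are the \emph{cursors}. In a sequence of frames produced by successive rounds, let $p_g(j)$ be the position of pointer $g$ in the frame of index $j$. It is nondecreasing in $j$, and round $j$ has cost $\sum_g(p_g(j+1)-p_g(j))$. Hence all rounds together cost at most $KN$.

For an input $v$, let $Z_j(v)$ be the frame whose $h$-th component is the first configuration of the run on $v$ in which head $h$ is on $a_j$. On $v$, round $j$ transforms $Z_j(v)$ into $Z_{j+1}(v)$, and its $h$-th passage is the part of the run in which head $h$ crosses block $j$. We call $Z_0(u),\ldots,Z_t(u)$ the \emph{actual frames}.

\begin{exa}
\label{exa:frames}
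Let $k=2$, and suppose that on a long stretch of text $M$ moves its heads alternately, with head~1 always $d$ or $d+1$ cells ahead of head~2. In the actual frame of index $j$, the pointers $(1,1)$, $(1,2)$, $(2,1)$ and $(2,2)$ are on the cells $a_j$, $a_j-d-1$, $a_j+d$ and $a_j$. Both visits to block $j$ take place in round $j$, however large $d$ is.
\end{exa}

\subsection{Scales}
\label{subsec:scales}

An integer $\tau\ge 2$, the \emph{scale}, determines the following parameters:
\begin{align*}
\Theta&:=\tau^{2K^2}, & \eta&:=(\tau^7\Theta)^{-K}, & \sigma&:=\eta/(\tau^2\Theta), & T&:=\tau^4/\sigma,\\
B&:=T^{6K^2}/\sigma, & D&:=\tau^2T, & L&:=\tau^4B^2D, & \Gamma&:=\tau^2L.
\end{align*}
All of these are powers of $\tau$ with integer exponents that depend only on $k$. Informally, distances up to $\tau$ are short and distances above $\Gamma$ are long. Write $\Gamma=\tau^{\gamma}$, and let
\[
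I:=\lceil 4K^2/\eps\rceil,\qquad \delta:=1/(4\gamma^I),\qquad b:=\lceil t^{2\delta}\rceil,\qquad \tau_\nu:=b^{\gamma^\nu}\ \text{ for }0\le\nu\le I.
\]
This is the $\delta$ of Theorem~\ref{thm:planted}. We use one of the scales $\tau=\tau_\nu$ with $\nu<I$, for which $\Gamma=\tau_{\nu+1}$. We have $\tau_I=O(\sqrt t)$ and $N=O(t^{1+\delta})$. So, for large $t$, each of these scales satisfies
\begin{equation}
\label{eq:sizes}
m\le\tau,\qquad |Q|\le\tau,\qquad N+1\le\tau t,\qquad t\le N+1\le 2^\tau,\qquad \Gamma\le t .
\end{equation}

An \emph{epoch} is a set of rounds $\{e,\ldots,e+L-1\}$, where $e$ is a multiple of $L$ and $e+L\le t$. We now single out the rounds at which the pointers are well separated at scale $\tau$. We need this notion for an arbitrary frame at the start of the epoch.

\begin{defi}
\label{def:clean}
Let an epoch start with round $e$, and let $Z_e,Z_{e+1},\ldots$ be obtained from a frame $Z_e$ by successive rounds on $u$. A round $j$ of the epoch is \emph{clean} if the following hold.
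\begin{enumerate}
\item[(C1)] We have $e+D\le j$ and $j+\tau<e+L$, and the rounds $e,\ldots,j-1$ cost at most $\Gamma/2$ in total.
\item[(C2)] In $Z_j$, any two pointers are at distance at most $\tau$ or more than $\Gamma$.
\item[(C3)] Every pointer $g$ is \emph{old}, meaning that $p_g(j)=p_g(e)$, or \emph{young}, meaning that $p_g(j)>p_g(j-\tau)$ and $p_g(j)\ge p_g(j-D)+2T$.
\item[(C4)] For every young pointer $g$, the cells $p_g(j),\ldots,p_g(j)+\tau+T$ are random cells.
\end{enumerate}
The \emph{window} of a clean round $j$ consists of the rounds $j,\ldots,j+\tau$. It is \emph{fast} if these rounds cost at most $T$ in total and no pointer that is old at $j$ moves in them. Otherwise it is \emph{slow}.
\end{defi}

Rounds outside the epochs are not clean. Whether $j$ is clean depends only on $Z_e,\ldots,Z_j$. In a clean round the cursors are young, since they move in every round. As positions are nondecreasing, we also have the following for every pointer $g$ and every position $p$:
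\begin{equation}
\label{eq:star}
\text{there are at most $\tau$ indices $j$ with } p_g(j-\tau)<p_g(j)=p .
\end{equation}

\begin{lem}
\label{lem:scale}
There is a $\nu<I$ such that, at scale $\tau_\nu$, the expected number of clean rounds for the actual frames is at least $(1-\eps/2-o(1))t$.
\end{lem}
\begin{proof}
Let the \emph{age} of pointer $g$ at $j$ be the least $d\le j$ with $p_g(j-d)<p_g(j)$, or $\infty$ if there is none. For each $j$ there are at most $2K^2$ ages and distances between pointers. They do not depend on the scale, and each lies in at most one of the $I$ intervals $(\tau_\nu,\tau_{\nu+1}]$. So for some $\nu$, the expected number of rounds $j$ with an age or a distance in this interval is at most $2K^2t/I\le\eps t/2$. Let $\tau:=\tau_\nu$. We show that, on every input, only $O(t/\tau)$ of the other rounds fail to be clean. All of them satisfy (C2).

At most $2KN/\Gamma$ epochs cost more than $\Gamma/2$. So the number of rounds that lie outside the epochs or violate (C1) is at most $L+(D+\tau)t/L+2KNL/\Gamma$, which is $O(t/\tau)$ by~\eqref{eq:sizes}.

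Now let $j$ satisfy (C1), and let $g$ be a pointer that is not old. Its age is less than $L\le\Gamma$, and hence at most $\tau$. So $g$ violates (C3) only if
\[
p_g(j-\tau)<p_g(j)<p_g(j-D)+2T .
\]
Consider the indices $j$ with this property among $D$ consecutive indices, and let $j'$ be the last of them. Each of them satisfies $p_g(j')-2T<p_g(j'-D)\le p_g(j)\le p_g(j')$, so by~\eqref{eq:star} there are at most $2T\tau$ of them. In total, this accounts for at most $2KT\tau\lceil t/D\rceil=O(t/\tau)$ rounds.

Finally, there are at most $m+1+2(\tau+T+1)$ positions at which a young pointer violates (C4). By~\eqref{eq:star}, this accounts for $O(\tau T)=O(t/\tau)$ rounds.
\end{proof}

For the rest of Section~\ref{sec:planted}, let $\tau$ be the scale given by Lemma~\ref{lem:scale}. Up to a fraction $\eps/2+o(1)$ of the rounds can fail to be clean. Slow windows are much rarer than that.

\begin{lem}
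\label{lem:slow}
On every input, the actual frames have $O(\sigma t/\tau^2)$ clean rounds with a slow window.
\end{lem}
\begin{proof}
Every round lies in at most $\tau+1$ windows, so at most $(\tau+1)KN/T$ windows cost more than $T$. If a pointer is old at $j$ and moves in the window of $j$, then this window contains the first round of the epoch in which that pointer moves. This happens for at most $K(\tau+1)t/L$ windows. Both bounds are $O(\tau^2t/T)=O(\sigma t/\tau^2)$.
\end{proof}

\subsection{Weights}
\label{subsec:weights}

A clean round $j$ is used to study block $j+\tau$, which lies a little ahead of the cursors. Whenever $j$ is clear from context, we write $i:=j+\tau$.

\begin{defi}
Let $Z$ be a frame of index $j$ with $i<t$, and let $v$ be an input. A step is \emph{marked} if it moves a head onto one of the cells $a_j$, $a_i$ and $a_{i+1}$. Carry out the rounds $j,\ldots,i$ from $Z$ on $v$. The \emph{record} $\rec(Z,v)$ consists of $k$ lists. The $h$-th list contains the first configuration of the $h$-th passage of round $i$, followed by all configurations of this passage that are reached by a marked step.
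\end{defi}

Each list has at most $3k$ entries. The last entries of the lists form the frame of index $i+1$, so $Z$ and the record determine how far each pointer moves in the window. The record also contains all that the rest of the run learns about block $i$.

\begin{lem}
\label{lem:paste}
Let $v$ and $v'$ differ only in block $i$, and let $Z:=Z_j(v)$. If $\rec(Z,v)=\rec(Z,v')$, then $Z_j(v')=Z$, and $M$ gives the same answer on $v$ and $v'$.
\end{lem}
\begin{proof}
In the run on $v$, let $c_0$ be the initial configuration, let $c_1,\ldots,c_{3k}$ be the configurations reached by marked steps, and let $c_{3k+1}$ be the configuration with all heads on $\dashv$. We claim that for each $\ell\le 3k$, the computation from $c_\ell$ on $v'$ reaches $c_{\ell+1}$, and that none of its steps before the last is marked.

A head can enter or leave block $i$ only in a marked step. So if no head is in block $i$ in $c_\ell$, then the steps from $c_\ell$ to $c_{\ell+1}$ do not read this block, and they are the same on $v'$. Otherwise some head $h$ is in block $i$ in $c_\ell$. Then $c_\ell$ and $c_{\ell+1}$ are consecutive entries of the $h$-th list of $\rec(Z,v)$, and hence of $\rec(Z,v')$. This means that on $v'$, the first marked step after $c_\ell$ leads to $c_{\ell+1}$, which proves the claim.

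So in both runs the marked steps reach the same configurations, and the final configuration is the same. The components of $Z_j$ are reached by marked steps, and the final configuration determines the answer.
\end{proof}

We give a round positive weight if overwriting block $i$ with the pattern leaves the record unchanged.

\begin{defi}
\label{def:weight}
For a clean round $j$ with frame $Z_j$, let
\[
C_j:=\{\,y\in\{0,1\}^m \mid \rec(Z_j,u[i\leftarrow y])=\rec(Z_j,u[i\leftarrow x])\,\}.
\]
The \emph{weight} of $j$ is $w_j:=1/\mu(C_j)$ if the window of $j$ is fast, $y_i\in C_j$, and $\mu(C_j)\ge 1/B$. In all other cases, including rounds that are not clean, $w_j:=0$. Let $W:=\frac1t\sum_{j<t}w_j$, where the weights are taken for the actual frames.
\end{defi}

\begin{lem}
\label{lem:weights}
For each answer $a\in\{\acc,\rej\}$, we have
\[
\E\bigl[W\cdot\ind_{M\text{ answers $a$ on }u}\bigr]\le\Pr[M\text{ answers $a$ on }u^*].
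\]
\end{lem}
\begin{proof}
Fix $j$ with $i<t$, and fix all of $u$ apart from $y_i$. This fixes $u':=u[i\leftarrow x]$, the frame $Z':=Z_j(u')$, and the set
\[
C':=\{\,y\mid\rec(Z',u'[i\leftarrow y])=\rec(Z',u')\,\},
\]
which contains $x$. If $y_i$ is such that $w_j>0$, then $\rec(Z_j(u),u)=\rec(Z_j(u),u')$. By Lemma~\ref{lem:paste}, we then have $Z_j(u)=Z'$, and so $C_j=C'$, and $M$ gives the same answer on $u$ and $u'$. Therefore, for every $y_i$,
\[
w_j\cdot\ind_{M\text{ answers $a$ on }u}\ \le\ \frac{\ind_{y_i\in C'}}{\mu(C')}\cdot\ind_{M\text{ answers $a$ on }u'} .
\]
The fraction has mean $1$ over $y_i$. Taking expectations bounds the mean of the left-hand side by $\Pr[M\text{ answers $a$ on }u[i\leftarrow x]]$. We sum over $j$ and divide by $t$.
\end{proof}

\subsection{Locality}
\label{subsec:locality}

We now show that the weight of a clean round depends on the positions of the pointers only through a small amount of data. Let $j$ be clean. By (C2), being at distance at most $\tau$ is an equivalence relation on the young pointers. We call its classes \emph{groups}. The \emph{leader} of a group is its leftmost pointer, with ties broken in a fixed order. For a leader at position $p$, the cells $p,\ldots,p+\tau$ are its \emph{near cells}, and the cells $p+\tau+1,\ldots,p+\tau+T$ are its \emph{far cells}. These are random cells by (C4), and by (C2) different leaders have none of them in common.

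\begin{exa}
In Example~\ref{exa:frames}, a clean round has one group if $2d+1\le\tau$, and three groups if $d>\Gamma$. If $\tau<d\le\Gamma$, then (C2) fails, and the rounds on this stretch of text are not clean.
\end{exa}

\begin{defi}
The \emph{type} $\theta$ of a clean round $j$ consists of:
\begin{itemize}
\item the $k$ states in $Z_j$;
\item the set of young pointers, and the symbols under the old pointers;
\item for each pair of pointers, the difference of their positions if its absolute value is at most $\tau$, and the symbol $\infty$ otherwise.
\end{itemize}
The \emph{near content} $\alpha$ and the \emph{far content} $\beta$ of the round are the binary words in the near cells and the far cells of all leaders, concatenated in a fixed order.
\end{defi}

We only consider types that occur in some clean round. For large $t$, their number is at most $\tau^k\cdot 2^K\cdot5^K\cdot(2\tau+2)^{K^2/2}\le\Theta$. The type determines the groups and their leaders.

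The leader of the group of the cursors is at a position in $[a_j-\tau,a_j]$. Block $i$ occupies the cells $a_j+\tau m,\ldots,a_j+(\tau+1)m-1$, where $\tau m>\tau$ and $(\tau+1)m\le T$. So block $i$ lies within the far cells of this leader, at an offset that is determined by $\theta$, and by (C2) no pointer of $Z_j$ is on it. We write $\beta[y]$ for $\beta$ with the content of block $i$ replaced by $y$.

\begin{lem}
\label{lem:local}
For every type $\theta$ there is a function $F_\theta(\alpha,\beta)$, defined for all binary words of the appropriate lengths and taking at most $\sigma B$ values apart from a special value $\bot$, with the following property. Let $j$ be a clean round with type $\theta$ and contents $\alpha$ and $\beta$, and let $y\in\{0,1\}^m$. If the window, carried out from $Z_j$ on $u[i\leftarrow y]$, is slow, then $F_\theta(\alpha,\beta[y])=\bot$. Otherwise $F_\theta(\alpha,\beta[y])$ is $\rec(Z_j,u[i\leftarrow y])$, with the position of each pointer given as its displacement from $Z_j$.
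\end{lem}
\begin{proof}
We define $F_\theta$ by simulating the window, keeping track of the states and the displacements. We stop with $\bot$ as soon as an old pointer has to move, or more than $T$ steps are needed. Until then, the simulation has all that it needs:
\begin{itemize}
\item An old pointer scans the symbol given in $\theta$. A young pointer starts at most $\tau$ cells to the right of its leader and moves at most $T$ cells, so its symbol is given by $\alpha$ or $\beta$.
\item If two pointers start at distance at most $\tau$, their difference is known from $\theta$ and the displacements. Otherwise they start more than $\Gamma>T$ cells apart and do not meet.
\item If a pointer starts within $\tau$ cells of the cursors, its position relative to $a_j$ is known, and so are its arrivals on $a_j,\ldots,a_{i+1}$. Every other pointer starts more than $\Gamma$ cells from $a_j$, so it either starts beyond $a_{i+1}$ or does not reach $a_j$. Hence the marked steps and the ends of the passages are known.
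\end{itemize}
This procedure can be run for arbitrary $\alpha$ and $\beta$. A value other than $\bot$ consists of $k$ lists with at most $3k$ entries each, and an entry is a state with $k$ displacements from $\{0,\ldots,T\}$. So the number of these values is at most $(1+\tau(T+1)^k)^{3k^2}\le T^{6K^2}=\sigma B$.
\end{proof}

Two windows that start in the same frame and have the same record are both fast or both slow. So by Lemma~\ref{lem:local}, the weight of a clean round is $w_j=w(\theta,\alpha,\beta,x)$, where the function $w$ is defined as follows. Let $C:=\{y\mid F_\theta(\alpha,\beta[y])=F_\theta(\alpha,\beta[x])\}$. Then $w(\theta,\alpha,\beta,x):=1/\mu(C)$ if $F_\theta(\alpha,\beta)=F_\theta(\alpha,\beta[x])\ne\bot$ and $\mu(C)\ge1/B$, and $w(\theta,\alpha,\beta,x):=0$ otherwise.

The automaton can prevent a round from having positive weight by making its window slow. By Lemma~\ref{lem:slow} it can rarely afford to, so we charge it $1/\sigma$ each time.

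\begin{defi}
The \emph{score} and the \emph{mean score} are
\[
X(\theta,\alpha,\beta,x):=w(\theta,\alpha,\beta,x)+\tfrac1\sigma\,\ind_{F_\theta(\alpha,\beta)=\bot},
\qquad
\varphi(\theta,\alpha,x):=\E_\beta\,X(\theta,\alpha,\beta,x),
\]
where $\beta$ is uniform. For a clean round $j$, we write $X_j$ and $\varphi_j$ for their values at the type and the contents of $j$. We call $(\theta,\alpha)$ \emph{bad for $x$} if $\varphi(\theta,\alpha,x)<1-1/\tau$, and we call a clean round \emph{bad} if $\varphi_j<1-1/\tau$.
\end{defi}

At most one of the two terms of the score is nonzero, so $X$ and $\varphi$ take values in $[0,B]$.

\begin{lem}
\label{lem:typical}
For all $\theta$ and $\alpha$, the probability over $x$ that $(\theta,\alpha)$ is bad for $x$ is at most $2\sigma\tau$.
\end{lem}
\begin{proof}
Let $\pi:=\Pr_\beta[F_\theta(\alpha,\beta)=\bot]$. Call $(\beta,x)$ \emph{exceptional} if $F_\theta(\alpha,\beta[x])=\bot$ or the set $C$ above has $\mu(C)<1/B$. Let $f(x)$ be the probability over $\beta$ that $(\beta,x)$ is exceptional. If we fix $\beta$ outside block $i$ and average $w$ over the content of this block, we get $0$ in the exceptional case and $1$ otherwise. Hence
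\[
\varphi(\theta,\alpha,x)=1-f(x)+\pi/\sigma .
\]
If $\pi\ge\sigma$, this is at least $1$ for every $x$. Now let $\pi<\sigma$. For uniform $\beta$ and $x$, the word $\beta[x]$ is uniform, so $F_\theta(\alpha,\beta[x])=\bot$ has probability $\pi$. For fixed $\beta$, the values other than $\bot$ divide the remaining $x$ into at most $\sigma B$ classes, and the classes of measure less than $1/B$ have total measure at most $\sigma$. So $\E_x f(x)\le2\sigma$. If $(\theta,\alpha)$ is bad for $x$, then $f(x)>1/\tau$, and the claim follows from Markov's inequality.
\end{proof}

\subsection{Concentration}
\label{subsec:concentration}

The automaton knows the pattern, and it chooses where its heads go. It remains to show that this does not allow it to keep the weight low.

\begin{lem}
\label{lem:W}
We have $\E[\max(0,1-W)]\le\eps/2+o(1)$.
\end{lem}

This rests on two further lemmas, one for each kind of content. Lemma~\ref{lem:near} shows that the automaton cannot often select a near content that is bad for the pattern. Lemma~\ref{lem:far} shows that the far contents behave like fresh random words.

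\begin{lem}
\label{lem:near}
With probability $1-o(1)$, the actual frames have at most $t/\tau$ bad clean rounds.
\end{lem}
\begin{proof}
Let $A_\theta(x)$ be the set of all $\alpha$ for which $(\theta,\alpha)$ is bad for $x$. By Lemma~\ref{lem:typical}, we have $\E_x\,\mu(A_\theta(x))\le2\sigma\tau$. So the probability that $\mu(A_\theta(x))>\eta$ for some $\theta$ is at most $2\sigma\tau\Theta/\eta=2/\tau$. We fix an $x$ for which this does not happen.

Suppose that there are more than $t/\tau$ bad clean rounds. Then more than $t/(\tau\Theta)$ of them have the same type $\theta$, and hence the same leaders. We say that two of these rounds \emph{conflict} if they have a near cell in common, that is, if some leader in one is within $\tau$ cells of some leader in the other. Leaders are young, so by~\eqref{eq:star} a round conflicts with at most $K^2(2\tau+1)\tau\le\tau^3$ rounds, including itself. We can therefore greedily choose $\ell:=\lceil t/(\tau^4\Theta)\rceil$ of them without conflicts between distinct rounds. Along these rounds, the position of each leader strictly increases.

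The tape thus has the following property, which does not refer to the run. For some type $\theta$, we can choose an increasing sequence of $\ell$ positions for each leader of $\theta$ so that the near cells of all these positions are pairwise disjoint intervals of random cells, and for each $\ell'\in[\ell]$ the $\ell'$-th positions have a near content in $A_\theta(x)$.

For a fixed type and fixed sequences, these $\ell$ near contents are independent and uniform. They all lie in $A_\theta(x)$ with probability at most $\eta^\ell$. For each of the at most $K$ leaders, the number of sequences is
\[
\binom{N+1}{\ell}\le\Bigl(\frac{3(N+1)}{\ell}\Bigr)^{\ell}\le(\tau^6\Theta)^\ell .
\]
So the property holds with probability at most $\Theta(\tau^6\Theta)^{K\ell}\eta^\ell=\Theta\tau^{-K\ell}$. This is $o(1)$, because $t\ge T\ge\tau^6\Theta$ gives $\ell\ge\tau^2$.
\end{proof}

The far cells may have been read long ago, by heads that are now far ahead. However, at the start of an epoch, all that the automaton has learned from them is contained in one frame, and there are few enough frames for a union bound.

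\begin{lem}
\label{lem:far}
With probability $1-o(1)$, the actual frames satisfy $\sum_{j\text{ clean}}(X_j-\varphi_j)\ge-t/\tau$.
\end{lem}
\begin{proof}
Fix $x$, an epoch starting at $e$, a residue $d\in\{0,\ldots,D-1\}$, and an arbitrary frame $Z_e$ of index $e$. The frame does not depend on the random cells. Consider the frames obtained from $Z_e$ by successive rounds on $u$. Let $s:=L/D=\tau^4B^2$, and call the rounds $j_\ell:=e+d+\ell D$ for $0\le\ell<s$ the \emph{samples}. Let $Y_\ell:=X_{j_\ell}-\varphi_{j_\ell}$ if $j_\ell$ is clean, and $Y_\ell:=0$ otherwise.

We reveal the random cells gradually. A cell is revealed when a pointer is on it. In addition, when we reach the frame of a clean sample, we reveal first its near cells and then its far cells. We claim that none of these far cells has been revealed before.

Let $j$ be a clean sample. We first check that every cell revealed before the near cells of $j$ lies in the interval $[p_g(e),p_g(j)]$ for some pointer $g$. This is clear for cells that a pointer has been on. Any other revealed cell lies in $[p_g(j'),p_g(j')+\tau+T]$ for an earlier clean sample $j'\le j-D$ and a pointer $g$ that is young at $j'$. This pointer has moved during the epoch, so it is not old at $j$. By (C3), we have $p_g(j)\ge p_g(j')+2T\ge p_g(j')+\tau+T$, as required.

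Now let $p$ be the position of a leader at $j$, and let $g$ be any pointer. If $p_g(j)\le p+\tau$, then the interval $[p_g(e),p_g(j)]$ lies to the left of the far cells of this leader. Otherwise (C2) gives $p_g(j)>p+\Gamma$, and (C1) gives
\[
p_g(e)\ge p_g(j)-\Gamma/2>p+\Gamma/2\ge p+\tau+T,
\]
so the interval lies to their right. The near cells of $j$ are also disjoint from its far cells. This proves the claim.

Just before the far cells of $j_\ell$ would be revealed, the revealed cells determine $Y_0,\ldots,Y_{\ell-1}$ and whether $j_\ell$ is clean. If it is, they also determine its type, its near content and the positions of its far cells. By the claim and (C4), its far content is then conditionally uniform, so $Y_\ell$ has conditional mean $0$. As $|Y_\ell|\le B$, Azuma's inequality gives
\[
\Pr\Bigl[\sum\nolimits_\ell Y_\ell\le-s/\tau\Bigr]\le\exp\Bigl(-\frac{s}{2\tau^2B^2}\Bigr)=\exp(-\tau^2/2).
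\]

By~\eqref{eq:sizes}, there are at most $(|Q|(N+1)^k)^k\le2^{2K\tau}$ frames of index $e$, and at most $t/s\le2^\tau$ pairs $(e,d)$. So with probability at least $1-2^{(2K+1)\tau}\exp(-\tau^2/2)=1-o(1)$, we have $\sum_\ell Y_\ell>-s/\tau$ for all choices of $e$, $d$ and $Z_e$ at once. In particular, this holds for $Z_e=Z_e(u)$. Every clean round is a sample for exactly one pair $(e,d)$, so summing over these pairs proves the lemma.
\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Lemma~\ref{lem:W}]
Let $G$ be the number of clean rounds for the actual frames. With probability $1-o(1)$, the conclusions of Lemmas~\ref{lem:near} and~\ref{lem:far} both hold. As $\varphi\ge0$, we then have
\[
\sum_{j\text{ clean}}X_j\ \ge\ \sum_{j\text{ clean}}\varphi_j-\frac t\tau\ \ge\ \Bigl(1-\frac1\tau\Bigr)\Bigl(G-\frac t\tau\Bigr)-\frac t\tau\ \ge\ G-\frac{3t}\tau .
\]
The left-hand side is $tW$ plus $1/\sigma$ times the number of clean rounds with a slow window. By Lemma~\ref{lem:slow}, the latter term is $O(t/\tau^2)$. So with probability $1-o(1)$, we have $1-W\le(1-G/t)+O(1/\tau)$. We always have $1-W\le1$ and $G\le t$, and Lemma~\ref{lem:scale} gives $\E[1-G/t]\le\eps/2+o(1)$.
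\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planted}]
For each answer $a$, Lemmas~\ref{lem:weights} and~\ref{lem:W} give
\begin{align*}
\Pr[M\text{ answers $a$ on }u]&\le\E\bigl[W\cdot\ind_{M\text{ answers $a$ on }u}\bigr]+\E[\max(0,1-W)]\\
&\le\Pr[M\text{ answers $a$ on }u^*]+\eps/2+o(1).
\end{align*}
As $M$ is normal, it always gives an answer. The inequalities for $\acc$ and $\rej$ together show that $\adv_{t,m,r}(M)\le\eps$ for large $t$.
\end{proof}

\section{Applying the Lower Bound: Coins, Counters and Space}
\label{sec:applying}

In this section, we use the suffix $\rho$ to extend Theorem~\ref{thm:planted} to stronger machines. A $k$-head automaton \emph{with $k$ counters} also has $k$ registers, which hold natural numbers and start at~$0$. Its observation includes which registers are zero, and a step may change each register by at most one.

\begin{thm}
\label{thm:general}
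For all $k\ge1$ and $\eps>0$ there is a $\delta>0$ such that the following holds for all sufficiently large $t$ and all $2\le m\le t^\delta$. Let $M$ be a (probabilistic) $k$-head automaton with at most $t^\delta$ states. Then $\adv_{t,m}(M)\le\eps$ in each of the following cases:
\begin{enumerate}
\item $M$ has $k$ counters, and its expected running time is at most $t^{1+\delta}$ on every input $x\#y$ with $x\in\{0,1\}^m$ and $y\in\{0,1\}^{tm}$;
\item $M$ has no counters, and its running time is unrestricted.
\end{enumerate}
\end{thm}
\begin{proof}
We start with the first case. Let $\delta_0$ be given by Theorem~\ref{thm:planted} for $3k+1$ heads and $\eps/2$. Let $\delta:=\delta_0/3$ and $r:=\lfloor t^{1+\delta_0}\rfloor$. We construct a deterministic $(3k+1)$-head automaton $M'$ without counters that simulates $M$ on $x\#y$ when it is given $x\#y\$\rho$.

The first $k$ heads act as the heads of $M$ and treat $\$$ as the endmarker. The other heads first move to the start of $\rho$, and $M'$ rejects if one of them ever reaches $\dashv$. Each counter is the distance between two of these heads. An increment moves the front head, a decrement moves the rear head, and the counter is zero if the two coincide.

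The last head supplies random bits, which we use as in the interval algorithm (see \cite{HH97}). A step of $M$ has at most $R:=6^k|Q|+2$ results. We split $[0,1]$ into intervals whose lengths are their probabilities. Then $M'$ reads the next bits of $\rho$ as the binary expansion of a real number, until the dyadic interval that they determine lies within one of these intervals. If this has not happened after $\ell:=\lceil3\log t\rceil$ bits, then $M'$ gives up and rejects. For each number of bits, at most $R$ dyadic intervals are undecided. So $M'$ gives up in a given step with probability at most $R2^{-\ell}$. As the other heads wait while the bits are read, the observation of $M$ remains available, and $M'$ needs only $O(|Q|R\ell)=O(t^{2\delta}\log t)$ states. For large $t$ this is at most $t^{\delta_0}$.

During the first $t^{1+2\delta}$ steps of $M$, no head moves more than $\ell t^{1+2\delta}<r$ cells within $\rho$, and the probability of giving up is at most $t^{1+2\delta}R2^{-\ell}=o(1)$. By Markov's inequality, $M$ runs for longer with probability at most $t^{-\delta}$. So for every input $x\#y$, the acceptance probability of $M'$ over $\rho$ differs from that of $M$ by $o(1)$. Therefore $\adv_{t,m}(M)\le\adv_{t,m,r}(M')+o(1)\le\eps$.

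For the second case, we replace $\delta$ with $\delta/2$ and apply Lemma~\ref{lem:normal}. The resulting automaton has $O(t^{\delta/2})$ states and halts after $k(m+1+tm)+1=O(t^{1+\delta/2})$ steps. So the first case applies to it with the original $\delta$.
\end{proof}

The conjecture for sensing heads now follows.

\begin{thm}
\label{thm:main}
For every $k$, no finite automaton with $k$ sensing one-way heads recognizes $\SM$, neither deterministically nor with bounded error. This remains true if the automaton only has to be correct on inputs $x\#y$ with $|x|\le\lceil2\log|y|\rceil$.
\end{thm}
\begin{proof}
Let $M$ be such an automaton, and let $m:=\lceil2\log t\rceil$. For large $t$, the second case of Theorem~\ref{thm:general} gives $\adv_{t,m}(M)\le1/4$. By Example~\ref{exa:advantage}, correctness on inputs with these lengths requires $\adv_{t,m}(M)\ge1/3-o(1)$.
\end{proof}

In particular, regular expressions with one back-reference cannot be simulated by deterministic automata with any number of sensing one-way heads. This removes the restriction to three sensing heads from Theorem~3 of \cite{Pet14}.

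As Theorem~\ref{thm:general} allows the automaton to depend on the input length, it also gives bounds on resources. We measure these as the maximum over all inputs of length at most $n$.

\begin{cor}
\label{cor:resources}
Let $k\ge1$.
\begin{enumerate}
\item Every probabilistic Turing machine with $k$ sensing one-way input heads that recognizes $\SM$ with bounded error uses $\Omega(\log n)$ work space, regardless of its running time.
\item There is a $\delta'>0$ such that every $k$-head automaton with $k$ counters that recognizes $\SM$ with bounded error has expected running time at least $n^{1+\delta'}$ for all large $n$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\delta$ be given by Theorem~\ref{thm:general} for $\eps=1/4$. For large $n$, let $t:=\lfloor n/(4\log n)\rfloor$ and $m:=\lceil2\log t\rceil$. The inputs of Example~\ref{exa:advantage} then have length at most $n$, and a correct machine has advantage more than $1/4$ on them.

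On these inputs, a Turing machine with work space $S(n)$ is a $k$-head automaton with $2^{O(S(n)+1)}$ states. This number must exceed $t^\delta$, so $S(n)=\Omega(\log n)$. An automaton with counters has a constant number of states, so its expected running time must exceed $t^{1+\delta}\ge n^{1+\delta/2}$.
\end{proof}

\begin{rem}
The space bound is tight for every $k\ge3$, by the algorithm of \cite{KR87}. The first head measures the input length, after which the machine draws a random prime with $O(\log n)$ bits. The second head computes the length and the fingerprint of the pattern. The second and third head then slide a window of this length over the text and maintain its fingerprint. So the bounded-error space complexity of string matching with $k\ge3$ one-way heads is $\Theta(\log n)$.
\end{rem}

\section{Conclusions and Future Work}
\label{sec:conclusions}

The conjecture of Galil and Seiferas was known for three sensing heads and for any number of non-sensing heads. In Section~\ref{sec:planted} we showed that, for any number of sensing heads, a deterministic automaton cannot detect a pattern that is planted in a random text. In Section~\ref{sec:applying} we extended this to automata with coins and counters. This proves the conjecture for sensing heads, and it determines the bounded-error space complexity of string matching with three or more one-way heads up to a constant factor.

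Our bounds leave several questions. The exponent $\delta$ decreases very quickly with $k$, as we pass through $O(k^4/\eps)$ scales, each of which is a power of the previous one. It would be interesting to know how the constants in Corollary~\ref{cor:resources} really depend on $k$. We also do not decide whether a \emph{deterministic} machine with one-way heads can do string matching in $O(\log n)$ space. An average-case argument such as ours cannot rule this out, because it would also apply to the Karp--Rabin algorithm.

Finally, Lemma~\ref{lem:far} relies on the fact that the starting frame of an epoch and the tape determine the whole epoch. This fails for nondeterministic automata, and we leave open whether they can recognize the complement of $\SM$ with one-way heads.

\end{document}
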